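\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\ccd}{\mathsf{cc}}
\newcommand{\rcc}{\mathsf{rcc}}
\newcommand{\cc}{\mathsf{cc_{best}^{1/3}}}
\newcommand{\conn}{\mathbf{CONN}}
\newcommand{\forest}{\mathbf{FOREST}}
\newcommand{\tree}{\mathbf{TREE}}
\newcommand{\rooted}{\mathbf{ROOTED}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cyc}{\operatorname{cyc}}

\title{The Communication Complexity of Connectivity\\ and the Width of its CNF-Encodings}
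\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine how wide a CNF-formula with auxiliary variables has to be to express that a graph is connected. This comes down to an old question in communication complexity, which we answer first: for every balanced partition of the potential edges of an $N$-vertex graph, both the non-deterministic and the bounded-error randomized communication complexity of connectivity are $\Theta(N\log N)$. The best earlier lower bounds that we know of are $\Omega(N\log\log N)$, due to Raz and Spieker, and $\Omega(N)$, due to Babai, Frankl and Simon, respectively. We then show that optimal clausal encodings of connectivity, of acyclicity and of being a spanning tree have treewidth $\Theta(N\log N)$. So no encoding can reproduce the single exponential algorithms known for connectivity problems on graphs of bounded treewidth. We also get tight bounds for deciding whether two perfect matchings form a Hamiltonian cycle, for the randomized communication complexity of bipartiteness, and for testing connectivity with cut queries.
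\end{abstract}

\section{Introduction}

A common way to solve a combinatorial problem is to encode it as a CNF-formula and to hand this formula to a general purpose algorithm. For algorithms that exploit tree decompositions, the quality of an encoding is measured by its width, since a formula of treewidth $k$ can be solved in time $2^{O(k)}$ times a polynomial. Mengel and Wallon~\cite{MW}, extending work of Briquel, Koiran and Meer~\cite{BKM}, studied which functions have encodings of small width. They showed that non-deterministic communication complexity bounds the width from below, no matter how auxiliary variables are used, and they determined in this way the optimal width for cardinality constraints and for permutation matrices.

One of the most basic global constraints, however, is not understood: that a set of selected edges forms a connected graph. On a graph of treewidth $k$, the usual encodings store a partition of every bag or a distance label for every vertex in it, which gives width of order $k\log k$ or more. For algorithms, the logarithmic factor is known to be unnecessary. Problems like Hamiltonian cycle and Steiner tree can be solved in time $2^{O(k)}$ times a polynomial by algebraic methods~\cite{CutCount,BCKN}. It is thus natural to ask whether there is also an encoding of width $O(k)$. The existence of these algorithms means that the usual reductions from the exponential time hypothesis cannot rule this out. The approach of~\cite{MW} could, but it requires the non-deterministic communication complexity of connectivity, for which a gap has remained since the work of Raz and Spieker~\cite{RS}.

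As a first main contribution, we close this gap, and with the same proof also the corresponding gap for randomized protocols. We show that if the potential edges of a graph on $N$ vertices are split between two players in any balanced way, then non-deterministic protocols and bounded-error randomized protocols both need $\Omega(N\log N)$ bits to decide connectivity (Theorem~\ref{thm:communication}). So, up to a constant factor, nothing is better than sending a spanning forest.

The communication complexity of connectivity has a long history. Babai, Frankl and Simon~\cite{BFS} proved a randomized lower bound of $\Omega(N)$. Hajnal, Maass and Tur\'an~\cite{HMT} proved that the deterministic complexity is $\Theta(N\log N)$ for every equipartition of the edges. Their proof is a rank argument, which applies neither to non-deterministic nor to bounded-error protocols. Raz and Spieker~\cite{RS} considered the case in which each player holds a perfect matching. They showed that the rank is then only $2^{O(N)}$ while the non-deterministic complexity is $\Omega(N\log\log N)$. Kluk and Nederlof~\cite{KN25} recently used this to bound the size of pure dynamic programming algorithms. For randomized protocols, $\Omega(N\log N)$ is known when there is only one message~\cite{SW}; for the general question and its role in query complexity, see e.g.~\cite{Apers}. We are not aware of any earlier superlinear lower bound for general randomized protocols.

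In a second main contribution, we answer the question on encodings. Optimal clausal encodings of connectivity, acyclicity and being a spanning tree on $N$ vertices have primal treewidth $\Theta(N\log N)$ (Theorem~\ref{thm:width}). Since the complete graph has treewidth $N-1$, the factor $\log k$ in the usual encodings cannot be avoided. This holds for encodings of any size and does not depend on complexity assumptions.

We finally give some applications outside of encodings. We determine the complexity of the matching problem of~\cite{RS}, show a tight randomized bound for bipartiteness, and show that the algorithm of~\cite{Apers} with $O(N)$ cut queries is optimal, see Section~\ref{sec:applications}.

The core of our proofs is a structural statement on pairs of permutations. Every large rectangle can be split into parts in which the number of short cycles is nearly Poisson distributed, with a mean that depends only on the marginal probabilities of single edges. Several ingredients are adapted from earlier work. Fixing values until a set becomes spread comes from lifting theorems~\cite{GLMWZ,GPW}, and has been used for permutations in~\cite{KZ}. Splitting a set until all simple statistics are concentrated is a regularity argument in the style of~\cite{TTV,Eldan}. Our Lemma~\ref{lem:tensor} is a relative of Yao's XOR lemma~\cite{GNW} in which tests are only charged for their description length. We also use a positivity argument for power sums~\cite{Montgomery} and Brun's sieve~\cite{AS}. The resulting inequality is an instance of the smooth rectangle bound~\cite{JK}.

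\section{Preliminaries}

We write $[t]=\{1,\ldots,t\}$ and $(x)_j=x(x-1)\cdots(x-j+1)$. Logarithms $\log$ are in base~$2$. For real functions or matrices $g,h$ on the same finite domain, $\langle g,h\rangle=\sum_x g(x)h(x)$.

\subsection{CNF-Encodings and their Width}

A \emph{clausal encoding} of a Boolean function $f$ in variables $X$ is a CNF-formula $F$ in variables $X\cup Y$ such that $f\equiv\exists Y\,F$. The variables in $Y$ are \emph{auxiliary}. They are \emph{dependent} if every model of $f$ has exactly one extension to a model of $F$. The \emph{primal graph} of $F$ connects two variables whenever they occur in a common clause, and the \emph{primal treewidth} of $F$ is the treewidth of this graph. We will mention several other width measures of formulas, but we use them only through results of~\cite{MW}, where their definitions can be found. For graph theory we follow~\cite{Diestel}.

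\subsection{Communication Complexity}

Let $f(x,y)$ be a Boolean function where Alice holds $x$ and Bob holds $y$. A \emph{rectangle} is a set of inputs of the form $A\times B$. The \emph{non-deterministic communication complexity} $\ccd(f)$ is the logarithm of the smallest number of rectangles whose union is $f^{-1}(1)$. The \emph{randomized communication complexity} $\rcc(f)$ is the smallest worst-case number of bits exchanged by a protocol with public coins that errs with probability at most $1/3$ on every input. Once its coins are fixed, a protocol with $c$ bits partitions the inputs into at most $2^c$ rectangles on each of which its output is constant, see~\cite{KN}.

If $f$ is a function in variables $X$ and $\Pi$ is a partition of $X$ between the players, we write $\ccd(f,\Pi)$ and $\rcc(f,\Pi)$. We call $\Pi$ \emph{balanced} if each player gets at least $|X|/3$ variables. The minimum of $\ccd(f,\Pi)$ over all balanced $\Pi$ is denoted by $\cc(f)$.

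\begin{theorem}[{\cite[Section~4]{MW}}]\label{thm:mw}
Every clausal encoding of a function $f$ has primal treewidth, incidence treewidth, dual treewidth and signed incidence cliquewidth $\Omega(\cc(f))$.
\end{theorem}

\subsection{Connectivity Constraints}

Take one variable for every pair of vertices in $[N]$. An assignment then describes a graph on $[N]$. The functions $\conn_N$, $\forest_N$ and $\tree_N$ accept if this graph is connected, acyclic, or both, respectively. The three functions agree on all graphs with exactly $N-1$ edges, and our hard inputs will be of this kind.

\begin{example}\label{ex:upper}
For every partition of the variables, Alice can send a spanning forest of her edges and say whether her edges contain a cycle. From this, Bob can evaluate all three functions. So their deterministic, non-deterministic and randomized communication complexities are $O(N\log N)$.
\end{example}

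\section{The Hard Instances}\label{sec:hard}

In this section, we introduce the problem from which all our lower bounds are derived. Let $D$ be a sufficiently large even integer and set
\[K=D^8,\qquad n=K^{80},\qquad \delta=K^{-20},\qquad \Lambda_0=\tfrac23\ln K.\]
We make no attempt to optimize these exponents. All constants hidden in asymptotic notation are absolute.

Fix disjoint sets $V,W$ of size $n$ and a set $Z\subseteq V$ of $n/K$ \emph{roots}. An \emph{instance} is a pair $(\alpha,\beta)$ of bijections from $W$ to $V$, where Alice holds $\alpha$ and Bob holds $\beta$. It defines a directed graph on $V$ that has an arc from $\alpha(u)$ to $\beta(u)$ for every \emph{label} $u\in W$. This graph is a disjoint union of cycles, where loops count as cycles of length~$1$. A cycle is \emph{rootless} if it avoids $Z$. The function $\rooted_n$ accepts an instance if it has no rootless cycle.

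Let $\calC$ be the set of accepted instances. Let $\calN$ be the set of instances that have exactly one rootless cycle or have a rootless cycle of length more than $K^2$. All instances in $\calN$ are rejected. We denote the uniform distribution on instances by $\mu$.

\begin{observation}\label{obs:measure}
We have $\mu(\calC)=1/K$ and $\mu(\calN)\le(\ln K+2)/K$.
\end{observation}
\begin{proof}
The arcs form a uniformly random permutation of $V$. Generate it by inserting the vertices one after the other, starting with the $z=n/K$ roots. The $i$-th vertex starts a new cycle with probability $1/i$, independently of the others, and otherwise joins an existing cycle. The rootless cycles are those started by a vertex that is not a root. So there is none with probability $\prod_{i=z+1}^n(1-1/i)=1/K$, and there is exactly one with probability $\frac1K\sum_{i=z+1}^n\frac1{i-1}\le(\ln K+1)/K$. The expected number of rootless cycles of length $\ell$ is at most $(1-1/K)^\ell$. Summing over $\ell>K^2$ gives at most $Ke^{-K}\le1/K$.
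\end{proof}

Our main technical result says that in large rectangles the ratio between $\calN$ and $\calC$ cannot be much smaller than it is overall.

\begin{theorem}\label{thm:rectangle}
Every rectangle $R$ of instances with $\mu(R)\ge D^{-n/8}$ satisfies
\[\mu(\calN\mid R)\ \ge\ \Lambda_0\cdot\mu(\calC\mid R)-K^{-2}.\]
\end{theorem}

Before we prove Theorem~\ref{thm:rectangle} in the next section, let us see what large rectangles can do.

\begin{example}
Let $p$ divide $n$, and split $V$ and $W$ into classes $V_i$ and $W_i$ of equal size, where $i\in\mathbb{Z}_p$. The instances with $\alpha(W_i)=V_i$ and $\beta(W_i)=V_{i+1}$ for all $i$ form a rectangle of measure at least $p^{-2n}$. In this rectangle, all cycle lengths are multiples of $p$.
\end{example}

So rectangles of the size we consider can exclude all cycles of length up to a small power of $n$. We therefore have to control correlations between polynomially many arcs, and we have to do so on cycles, which are a very rare kind of tuple of arcs. We will show that, after a decomposition, the only obstacles to short cycles are those visible in the marginals, as in the example. These obstacles disappear for lengths well above $D$.

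\begin{corollary}\label{cor:rooted}
Both $\ccd(\rooted_n)$ and $\rcc(\rooted_n)$ are $\Omega(n\log n)$.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:rectangle}, every rectangle contained in $\calC$ has measure less than $D^{-n/8}$. So at least $D^{n/8}/K$ rectangles are needed to cover $\calC$. Since $D=n^{1/640}$, this gives the first bound.

For the second, note that every rectangle $R$, large or not, satisfies
\[\mu(\calN\cap R)\ge\Lambda_0\,\mu(\calC\cap R)-K^{-2}\mu(R)-\Lambda_0D^{-n/8}.\]
Take a randomized protocol with $c$ bits. For every choice of its coins, sum this inequality over the accepting rectangles, which are disjoint. Averaging over the coins gives
\[\tfrac13\mu(\calN)\ge\tfrac23\Lambda_0\,\mu(\calC)-K^{-2}-2^c\Lambda_0D^{-n/8}.\]
By Observation~\ref{obs:measure}, we get $2^c\Lambda_0D^{-n/8}\ge(\frac19\ln K-1)/K\ge\Lambda_0/(7K)$. Thus $2^c\ge D^{n/8}/(7K)$.
\end{proof}

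\section{Cycles in Large Rectangles}\label{sec:cycles}

In this section, we prove Theorem~\ref{thm:rectangle}. We first decompose a large rectangle into pseudorandom parts. We then compute the factorial moments of the number of short rootless cycles in every part, show that its mean is large, and conclude with a sieve.

\subsection{From Large Rectangles to Good Rectangles}

A \emph{state} $(A,B,I)$ consists of a non-empty rectangle $A\times B$ and a set $I\subseteq W$ such that all $\alpha\in A$ agree on $I$ and all $\beta\in B$ agree on $I$. The arcs with labels in $I$ are then the same for all instances of the state, and we call them \emph{pinned}. They partition $V$ into cycles and maximal paths, where a path may be a single vertex. Let $V'$ be the set of these paths, let $W'=W\setminus I$, and let $m=n-|I|$. Then $|V'|=|W'|=m$.

An arc that is not pinned leaves the last vertex of a path and enters the first vertex of a path. So every $\alpha\in A$ induces a bijection from $W'$ to $V'$, which in turn determines $\alpha$, and the same is true for $B$. We identify $A$ and $B$ with these sets of bijections and call the resulting instances \emph{reduced}. An element of $V'$ is a root if it contains a vertex of $Z$, so $V'$ has at most $n/K$ roots. The cycles of a reduced instance correspond to those cycles of the original instance that are not completely pinned. This correspondence preserves being rootless, and the reduced cycle is never longer than the original one.

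For a bijection $\alpha:W'\to V'$, let $M_\alpha$ be the $V'\times W'$ matrix with entry $1$ at the positions $(\alpha(u),u)$ and $0$ elsewhere. In the following definitions, $\alpha$ is uniformly distributed in $A$ and $P=\E M_\alpha$.
\begin{itemize}
\item $A$ is \emph{spread} if $\Pr[\alpha|_J=\gamma]\le(D/m)^{|J|}$ for all $J\subseteq W'$ and all $\gamma:J\to V'$.
\item A \emph{test} is a function $h:V'\times W'\to[-1,1]$. We say that $\alpha$ \emph{passes} $h$ if $|\langle h,M_\alpha-P\rangle|\le\delta m$.
\item $A$ is \emph{regular} if for every family of at most $2^{K^{27}}$ tests, $\alpha$ passes all of them with probability at least $1-K^{-3}$.
\end{itemize}
The same definitions apply to $B$. A state is \emph{good} if $m\ge n/2$ and both $A$ and $B$ are spread and regular.

\begin{lemma}\label{lem:decompose}
Every rectangle $R$ with $\mu(R)\ge D^{-n/8}$ can be partitioned into states such that the good states contain at least a $(1-2K^{-3})$-fraction of $R$.
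\end{lemma}
\begin{proof}
We start with $R$ and $I=\emptyset$ and repeatedly split states in one of two ways. We describe the steps for $A$; those for $B$ are symmetric.
\begin{itemize}
\item \emph{Pinning step.} If $A$ is not spread, choose $J$ and $\gamma$ that witness this and let $A_1=\{\alpha\in A\mid\alpha|_J=\gamma\}$. Split $B$ into sets $B_y$ according to the value $y$ of $\beta|_J$. The new states are $(A\setminus A_1,B,I)$ and all $(A_1,B_y,I\cup J)$.
\item \emph{Testing step.} If $A$ is not regular, choose an ordered family of tests that witnesses this. Split $A$ according to the first test that $\alpha$ fails and the sign of the deviation, with one further part for those $\alpha$ that pass all tests. This gives at most $2^{K^{27}+2}$ parts. We leave $B$ and $I$ unchanged.
\end{itemize}
Empty parts are dropped. Let $r$ be the number of testing steps that led to a state. We stop splitting a state when it is good, when $m<n/2$, or when $r=K^{47}$. Every step enlarges $I$ or shrinks the rectangle, so the process ends.

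Choose an instance uniformly in $R$ and follow the states that contain it. Conditioned on the states seen so far, the instance is uniform in the current one. We bound the probabilities of the two bad ways to stop.

\begin{claim}
The process stops with $m<n/2$ with probability at most $K^{-3}$.
\end{claim}
\begin{proof}
We show that
\[\Psi=\frac{m!}{\sqrt{|A||B|}}\cdot D^{|I|/4}\cdot2^{-r(K^{27}+2)/2}\]
does not increase in expectation. In a testing step whose parts have probabilities $w_i$, its expectation is multiplied by $2^{-(K^{27}+2)/2}\sum_i\sqrt{w_i}$, which is at most $1$ by Cauchy--Schwarz.

In a pinning step, let $j=|J|\ge1$, $p=|A_1|/|A|>(D/m)^j$ and $p_y=|B_y|/|B|$. There are at most $(m)_j$ values $y$, and $(m)_j\ge(m/e)^j$. So the expectation of $\Psi$ is multiplied by
\[\sqrt{1-p}+\frac{D^{j/4}}{(m)_j}\sum_y\sqrt{p\,p_y}\ \le\ 1-\frac p2+\frac{p\,D^{j/4}}{\sqrt{p\,(m)_j}}\ \le\ 1-\frac p2+p\Big(\frac{e}{\sqrt D}\Big)^{j/2}\ \le\ 1.\]

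Initially, $\Psi=\mu(R)^{-1/2}\le D^{n/16}$. We always have $|A|,|B|\le m!$ and $r(K^{27}+2)\le n$. So if $m<n/2$, then $\Psi\ge D^{n/8}2^{-n}$. By Markov's inequality, this happens with probability at most $2^nD^{-n/16}\le K^{-3}$.
\end{proof}

\begin{claim}
The process stops with $r=K^{47}$ with probability at most $K^{-3}$.
\end{claim}
\begin{proof}
Let $\Phi=\sum_{u\in W}\big(H(\alpha(u))+H(\beta(u))\big)$, where $H$ is the entropy in nats under the uniform distribution on the current state. Then $0\le\Phi\le2n\ln n$, and no step increases $\Phi$ in expectation because entropy is concave.

Consider a testing step with parts $A_i$ of probabilities $w_i$, and let $P_i$ be the mean of $M_\alpha$ over $A_i$. The expected decrease of $\Phi$ is $m\sum_iw_i\,\mathrm{KL}(P_i/m\,\|\,P/m)$, where $\mathrm{KL}$ is the Kullback--Leibler divergence. If the members of $A_i$ fail a test $h$, they do so with the same sign, and hence $|\langle h,P_i-P\rangle|>\delta m$. Then $\|P_i/m-P/m\|_1>\delta$, and the divergence is at least $\delta^2/2$ by Pinsker's inequality. These parts have total probability more than $K^{-3}$. So the expected decrease is at least $mK^{-3}\delta^2/2\ge nK^{-43}/4$.

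It follows that the expected number of testing steps is at most $8K^{43}\ln n\le K^{44}$, and Markov's inequality gives the claim.
\end{proof}

In all other cases the process stops in a good state.
\end{proof}

\subsection{From Linear Tests to Multilinear Tests}

Regularity only speaks about linear functions of $M_\alpha$, while cycles are counted by polynomials of high degree. The next lemma bridges this gap. It will be crucial that its bound decreases exponentially with the degree although the number of tests stays small.

\begin{lemma}\label{lem:tensor}
Let $\Omega$ be a finite set, $t\ge1$, $q=\lceil t/\delta\rceil$ and $T:\Omega^t\to[-1,1]$. There is a family $\calG$ of at most $(2|\Omega|)^{4tq}$ functions from $\Omega$ to $[-1,1]$ with the following property. If $s$ and $p$ are probability distributions on $\Omega$ with $|\langle h,s-p\rangle|\le\delta$ for all $h\in\calG$, then
\[\big|\langle T,(s-p)^{\otimes t}\rangle\big|\le(4\sqrt\delta)^t.\]
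\end{lemma}
\begin{proof}
\emph{Contracting} a coordinate of $T$ with a function $\psi:\Omega\to\mathbb{R}$ means multiplying by $\psi$ in this coordinate and summing over it. A \emph{sample} is a function $\frac1q\sum_{k=1}^q\pm\mathbf 1_{x_k}$ with $x_1,\ldots,x_q\in\Omega$ and arbitrary signs.

Consider all functions $g:\Omega\to\mathbb{R}$ that arise from $T$ by leaving one coordinate free, contracting some of the other coordinates with one sample each, and fixing the remaining ones to elements of $\Omega$. Let $\calG$ consist of the functions $h_{g,\theta}=\operatorname{sign}(g)\cdot\mathbf 1[|g|>\theta]$ for all these $g$ and all $\theta\ge0$. There are at most $t\,2^t|\Omega|^t(2|\Omega|)^{tq}$ functions $g$, and each gives at most $|\Omega|+1$ functions $h_{g,\theta}$. So $\calG$ has the claimed size.

Now let $s$ and $p$ be as in the statement. Set $\varphi=(s-p)/2$ and $\nu=(s+p)/2$, and write $\|g\|^2=\E_{x\sim\nu}\,g(x)^2$. We have $g=\int_0^\infty h_{g,\theta}\,d\theta$ and $|\varphi|\le\nu$. So Chebyshev's inequality shows for every $g$ as above that
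\begin{equation}\label{eq:selfnormal}
|\langle g,\varphi\rangle|\le\int_0^\infty\min\Big(\frac\delta2,\frac{\|g\|^2}{\theta^2}\Big)\,d\theta=\sqrt{2\delta}\,\|g\|.
\end{equation}

We can estimate $\varphi$ by a random sample $\hat\varphi$. Each of its $q$ terms is independently either $+\mathbf 1_x$ with $x\sim s$ or $-\mathbf 1_x$ with $x\sim p$, with probability $1/2$ each. Then $\E\hat\varphi=\varphi$, and for every $f:\Omega\to\mathbb{R}$,
\begin{equation}\label{eq:variance}
\E\langle f,\hat\varphi\rangle^2\le\langle f,\varphi\rangle^2+\tfrac1q\|f\|^2.
\end{equation}

For $S\subseteq[t]$, let $T_S$ be the result of contracting all coordinates in $S$ with $\varphi$. Let $\omega(S)$ be the expectation of $T_S^2$ when the remaining coordinates are drawn independently from $\nu$. We show by induction on $|S|$ that $\omega(S)\le(4\delta)^{|S|}$. This is clear for $S=\emptyset$.

Otherwise, choose $i\in S$ and let $S'=S\setminus\{i\}$. For an assignment $e$ to the coordinates outside $S$, let $g_e$ be the random function that we get by fixing $e$, leaving $i$ free, and contracting the coordinates in $S'$ with independent copies of $\hat\varphi$. Then $T_S(e)=\E\langle g_e,\varphi\rangle$. By Jensen's inequality and~\eqref{eq:selfnormal}, we get $T_S(e)^2\le2\delta\,\E\|g_e\|^2$. We average over $e$ and apply~\eqref{eq:variance} to each coordinate of $S'$ in turn. This gives
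\[\omega(S)\le2\delta\sum_{U\subseteq S'}q^{-|S'\setminus U|}\,\omega(U)\le2\delta\Big(4\delta+\frac1q\Big)^{|S'|}\le2\delta\,(4\delta)^{|S'|}\Big(1+\frac1{4t}\Big)^t\le(4\delta)^{|S|}.\]
The lemma follows since $|\langle T,(s-p)^{\otimes t}\rangle|=2^t\sqrt{\omega([t])}$.
\end{proof}

\subsection{Counting Short Cycles}

For this subsection and the next, fix a good state $(A,B,I)$. For a reduced instance $(\alpha,\beta)$, we write $a=M_\alpha$ and $b=M_\beta^{\mathsf T}$, so that $ab$ is the adjacency matrix of the instance. Let $P$ be the mean of $a$ over $A$, and let $Q$ be the mean of $b$ over $B$. Both matrices are doubly stochastic, and by spreadness their entries are at most $D/m$. We will often use that an upper bound on the entries of a non-negative matrix is preserved under multiplication, on either side, by a non-negative matrix whose row and column sums are at most $1$.

Let $P^\circ$ be the matrix $P$ with the rows of all roots set to $0$. We define
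\[c_\ell(b)=\tr\big((P^\circ b)^\ell\big),\qquad c_\ell=\tr\big((P^\circ Q)^\ell\big),\qquad\Lambda=\sum_{\ell=1}^{K^2}\frac{c_\ell}{\ell}.\]
Let $X$ be the number of rootless cycles of length at most $K^2$ in a reduced instance. A Poisson variable of mean $\Lambda$ has factorial moments $\Lambda^j$. We show that $X$ has nearly the same ones.

\begin{lemma}\label{lem:moments}
There are $A'\subseteq A$ and $B'\subseteq B$, each of relative size at least $1-K^{-3}$, such that for a uniform instance from $A'\times B'$, for $\zeta=3K^{-7}$ and for all $j\in[K]$,
\begin{equation}\label{eq:moments}
\big|\E(X)_j-\Lambda^j\big|\le(\Lambda+\zeta)^j-\Lambda^j.
\end{equation}
\end{lemma}
\begin{proof}
Set $\varepsilon_\ell=\ell K^{-9}$. We proceed with three claims, the first of which defines $B'$.

\begin{claim}\label{clm:bob}
There is a set $B'\subseteq B$ of relative size at least $1-K^{-3}$ such that $|c_\ell(b)-c_\ell|\le\varepsilon_\ell$ for all $\beta\in B'$ and all $\ell\ge1$.
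\end{claim}
\begin{proof}
The trace of $P^\circ(b-Q)$ is a linear function of $b-Q$ with coefficients in $[0,D/m]$. Each of the $m^2$ entries of $P^\circ(b-Q)P^\circ$ is a linear function of $b-Q$ with coefficients in $[0,(D/m)^2]$. After scaling, these are $m^2+1$ tests. Let $B'$ be the set of those $\beta$ that pass all of them. By regularity, $B'$ has the claimed size.

For $\beta\in B'$, the trace has absolute value at most $D\delta$, which settles $\ell=1$. The entries have absolute value at most $D^2\delta/m$. For $\ell\ge2$, replace the $\ell$ copies of $b$ in $c_\ell(b)$ by $Q$, one at a time. By cyclicity of the trace, each replacement changes the value by $\tr(P^\circ(b-Q)P^\circ L)$, where $L$ is a non-negative matrix whose entries sum to at most $m$. So the total change is at most $\ell D^2\delta\le\varepsilon_\ell$.
\end{proof}

Consider lengths $\ell_1,\ldots,\ell_j\in[K^2]$, where $j\le K$, and let $t=\sum_i\ell_i\le K^3$. Fix a permutation $\pi$ of $[t]$ with $j$ cycles, which we call \emph{blocks}, such that the $i$-th block has length $\ell_i$. For any $V'\times W'$ matrix $M$, define
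\[\cyc(M,b)=\sum_{v_1,\ldots,v_t}\ \sum_{u_1,\ldots,u_t}\ \prod_{k=1}^tM(v_k,u_k)\,b(u_k,v_{\pi(k)}).\]
Here the $v_k$ range over \emph{pairwise distinct} elements of $V'$ that are not roots, and the $u_k$ range over $W'$. Then $\cyc(a,b)$ counts the tuples of $j$ distinct rootless cycles of the given lengths with one marked vertex on each. So
\begin{equation}\label{eq:factorial}
(X)_j=\sum_{\ell_1,\ldots,\ell_j\in[K^2]}\frac{\cyc(a,b)}{\ell_1\cdots\ell_j}.
\end{equation}
We abbreviate $\Gamma_r=\prod_{i=1}^j(c_{\ell_i}+r\varepsilon_{\ell_i})$. Note that $\Gamma_{r+1}-\Gamma_r$ does not decrease with $r\ge0$.

\begin{claim}\label{clm:distinct}
For all $\beta\in B'$ we have $|\cyc(P,b)-\Gamma_0|\le\Gamma_2-\Gamma_0$.
\end{claim}
\begin{proof}
If we drop the condition that the $v_k$ are distinct, the sum $\cyc(P,b)$ becomes $\prod_ic_{\ell_i}(b)$. By Claim~\ref{clm:bob}, this differs from $\Gamma_0$ by at most $\Gamma_1-\Gamma_0$.

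It remains to bound the added terms. All positive powers of $P^\circ b$ have entries at most $D/m$. Fix positions $k\ne k'$ and consider the terms with $v_k=v_{k'}$. The one or two blocks containing $k$ and $k'$ then form two closed walks from a common vertex, so together they contribute a factor of at most $m(D/m)^2\le K^{-18}$. Every other block $i$ contributes $c_{\ell_i}(b)$. There are at most $\ell_i^2$ pairs of positions inside block $i$, and $\ell_i^2K^{-18}\le\varepsilon_{\ell_i}$. There are $\ell_i\ell_{i'}$ pairs between blocks $i$ and $i'$, and $\ell_i\ell_{i'}K^{-18}=\varepsilon_{\ell_i}\varepsilon_{\ell_{i'}}$. So the added terms sum to at most
\[\prod_i\big(c_{\ell_i}(b)+\varepsilon_{\ell_i}\big)-\prod_ic_{\ell_i}(b)\le\Gamma_2-\Gamma_1.\qedhere\]
\end{proof}

\begin{claim}\label{clm:alice}
There is a set $A'\subseteq A$ of relative size at least $1-K^{-3}$ such that for all $\alpha\in A'$ and all choices of $j$ and of the lengths,
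\[\big|\E_{\beta\in B'}\big[\cyc(a,b)-\cyc(P,b)\big]\big|\le\Gamma_2-\Gamma_1.\]
\end{claim}
\begin{proof}
Write each of the $t$ copies of $a$ in $\cyc(a,b)$ as $P+(a-P)$ and expand. With $\Omega=V'\times W'$, this gives
\begin{equation}\label{eq:expand}
\E_{\beta\in B'}\big[\cyc(a,b)-\cyc(P,b)\big]=\sum_{\emptyset\ne S\subseteq[t]}\big\langle T^S,(a-P)^{\otimes S}\big\rangle,
\end{equation}
where $T^S:\Omega^S\to\mathbb{R}_{\ge0}$ is defined as follows. Given the pairs $(v_k,u_k)$ for $k\in S$, we sum
\[\prod_{k\notin S}P(v_k,u_k)\prod_{k=1}^tb(u_k,v_{\pi(k)})\]
over all remaining $v_k$ and $u_k$, subject to the same conditions on $v_1,\ldots,v_t$ as before, and take the mean over $\beta\in B'$. Note that $T^S$ does not depend on $\alpha$.

Let $C_S$ be the product of $c_{\ell_i}+\varepsilon_{\ell_i}$ over the blocks $i$ that are disjoint from $S$. We show that all values of $T^S$ satisfy
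\begin{equation}\label{eq:bounded}
T^S\le(2D/m)^{|S|}\,C_S.
\end{equation}
We may assume that the given $v_k$ are distinct, as otherwise the value is $0$. We drop the distinctness conditions for the remaining $v_k$. For fixed $\beta\in B'$, the sum then factorizes. A block $i$ disjoint from $S$ contributes $c_{\ell_i}(b)\le c_{\ell_i}+\varepsilon_{\ell_i}$. The other blocks are cut into segments, one for each $k\in S$. This segment runs from $k$ to $k'=\pi^d(k)$, where $d\ge1$ is minimal with $\pi^d(k)\in S$, and it contributes $\big(b(P^\circ b)^{d-1}\big)(u_k,v_{k'})$.

If $d\ge2$, this factor is at most $D/m$. If $d=1$, it is the indicator of $\beta(u_k)=v_{k'}$. Suppose that $d_1$ segments have $d=1$. Their conditions prescribe $d_1$ distinct values of $\beta$, so they are either contradictory or concern $d_1$ distinct labels. Since $B$ is spread and $|B'|\ge|B|/2$, they hold for at most a $2(D/m)^{d_1}$-fraction of $B'$. This proves~\eqref{eq:bounded}.

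We apply Lemma~\ref{lem:tensor} to $T^S$, divided by the bound in~\eqref{eq:bounded}, for all choices of the lengths and of $S$. There are at most $(K^2+1)^K2^{K^3}$ such choices. We always have $|S|\le K^3$ and $q\le K^{23}$, so each choice gives at most $(2n^2)^{4K^{26}}$ tests. Since $\log n=80\log K$, these are at most $2^{K^{27}}$ tests in total. Let $A'$ be the set of those $\alpha$ that pass all of them. By regularity, $A'$ has the claimed size.

For $\alpha\in A'$, we use Lemma~\ref{lem:tensor} with $s=a/m$ and $p=P/m$. It bounds the absolute value of the term of $S$ in~\eqref{eq:expand} by $\xi^{|S|}C_S$, where $\xi=8D\sqrt\delta=8DK^{-10}$. For $\ell\le K^2$ we have $(1+\xi)^\ell-1\le2\ell\xi\le\varepsilon_\ell$. Thus
\[\sum_{S\ne\emptyset}\xi^{|S|}C_S=\prod_i\big(c_{\ell_i}+\varepsilon_{\ell_i}+(1+\xi)^{\ell_i}-1\big)-\Gamma_1\le\Gamma_2-\Gamma_1.\qedhere\]
\end{proof}

By Claims~\ref{clm:distinct} and~\ref{clm:alice}, the mean of $\cyc(a,b)$ over $A'\times B'$ differs from $\Gamma_0$ by at most $\Gamma_3-\Gamma_0$. We insert this into~\eqref{eq:factorial}. Since $\sum_{\ell\le K^2}3\varepsilon_\ell/\ell=\zeta$, we get~\eqref{eq:moments}.
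\end{proof}

\subsection{The Mean is Large}

Individual values $c_\ell$ can vanish, as we have seen in Section~\ref{sec:hard}. We now show that their weighted sum is nevertheless large.

\begin{lemma}\label{lem:mean}
We have $\Lambda\ge\Lambda_0$.
\end{lemma}
\begin{proof}
The matrix $M=PQ$ is doubly stochastic with entries at most $D/m$. Its eigenvalues $\lambda_1,\ldots,\lambda_m$ lie in the closed unit disk, and one of them is $1$. By Schur's inequality, $\sum_i|\lambda_i|^2$ is at most the sum of the squared entries of $M$, which is at most $D$.

Every complex $w$ with $|w|<1$ satisfies $\operatorname{Re}\frac{w^2}{1-w}\ge-6|w|^2$. For $|w|\le1/2$, this holds since $|1-w|\ge1/2$. For $|w|>1/2$, we use $\frac{w^2}{1-w}=\frac w{1-w}-w$ and $\operatorname{Re}\frac w{1-w}\ge-\frac12$. So for $0<y<1$,
\[\sum_{\ell\ge2}\tr(M^\ell)\,y^\ell=\sum_i\operatorname{Re}\frac{(y\lambda_i)^2}{1-y\lambda_i}\ge\frac{y^2}{1-y}-6D.\]
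We divide by $y$ and integrate from $1-1/D$ to $x=1-D/K$. Since all traces are non-negative, we obtain
\[\sum_{\ell\ge1}\tr(M^\ell)\frac{x^\ell}\ell\ge\ln\frac K{D^2}-13.\]
As $\tr(M^\ell)\le D$, the terms with $\ell>K^2$ contribute at most $Dx^{K^2}/(1-x)\le1$.

Finally, $c_\ell$ is the total weight in $M$ of the closed walks of length $\ell$ that avoid the roots. There are at most $n/K\le2m/K$ roots, and the closed walks that visit a given root at a given position have total weight at most $D/m$. So $c_\ell\ge\tr(M^\ell)-2\ell D/K$. Since $\frac{2D}K\sum_{\ell\ge1}x^\ell\le2$, we conclude that
\[\Lambda\ge\sum_{\ell\le K^2}c_\ell\frac{x^\ell}\ell\ge\ln\frac K{D^2}-16=\tfrac34\ln K-16\ge\Lambda_0.\qedhere\]
\end{proof}

\subsection{Putting Things Together}

It remains to pass from moments to probabilities.

\begin{lemma}\label{lem:sieve}
Let $X$ be a random variable with values in the non-negative integers that satisfies~\eqref{eq:moments} for all $j\in[K]$, for some $\Lambda\ge\Lambda_0$ and $0\le\zeta\le3K^{-7}$. Then
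\[\Pr[X=1]\ge\Lambda_0\Pr[X=0]-O(K^{-3}\ln K).\]
\end{lemma}
\begin{proof}
First assume $\Lambda\le3\ln K$. Since $K$ is even, the Bonferroni inequalities give
\[\Pr[X=0]\le\sum_{j=0}^K(-1)^j\frac{\E(X)_j}{j!},\qquad\Pr[X=1]\ge\sum_{j=1}^K(-1)^{j-1}\frac{\E(X)_j}{(j-1)!}.\]
Replacing $\E(X)_j$ by $\Lambda^j$ changes the first sum by at most $e^{\Lambda+\zeta}-e^\Lambda=O(K^{-4})$. It changes the second by at most $(\Lambda+\zeta)e^{\Lambda+\zeta}-\Lambda e^\Lambda=O(K^{-4}\ln K)$. Extending the sums to infinity changes them by $o(K^{-4})$. Thus
\[\Pr[X=0]\le e^{-\Lambda}+O(K^{-4}),\qquad\Pr[X=1]\ge\Lambda e^{-\Lambda}-O(K^{-4}\ln K),\]
and the statement follows from $\Lambda\ge\Lambda_0$.

If $\Lambda>3\ln K$, let $\theta=3\ln K/\Lambda$ and let $X'$ be the number of successes in $X$ independent trials with success probability $\theta$. Then $\E(X')_j=\theta^j\E(X)_j$, so $X'$ satisfies~\eqref{eq:moments} with $3\ln K$ and $\theta\zeta$ in place of $\Lambda$ and $\zeta$. The first case gives $\Pr[X=0]\le\Pr[X'=0]=O(K^{-3})$, which suffices.
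\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:rectangle})]
We first show that every good state $(A,B,I)$ satisfies
\begin{equation}\label{eq:state}
\mu(\calN\mid A\times B)\ge\Lambda_0\,\mu(\calC\mid A\times B)-O(K^{-3}\ln K).
\end{equation}
If the pinned arcs contain a rootless cycle, the state has no instance in $\calC$ and there is nothing to show. Otherwise, the rootless cycles of an instance are exactly those of its reduced instance. So all instances in $\calC$ have $X=0$. An instance with $X=1$ either has exactly one rootless cycle or has another one of length more than $K^2$, so it lies in $\calN$. Lemmas~\ref{lem:moments}, \ref{lem:mean} and~\ref{lem:sieve} thus give~\eqref{eq:state} for $A'\times B'$ in place of $A\times B$. The remaining instances are at most a $2K^{-3}$-fraction of $A\times B$, so including them adds at most $2\Lambda_0K^{-3}$ to the error.

Now we average~\eqref{eq:state} over the partition of $R$ from Lemma~\ref{lem:decompose}. The states that are not good again add at most $2\Lambda_0K^{-3}$. The total error is $O(K^{-3}\ln K)$, which is at most $K^{-2}$ for large $D$.
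\end{proof}

\section{Width vs. Connectivity}

In this section, we go from $\rooted_n$ to connectivity, first for protocols and then for encodings. For an instance $(\alpha,\beta)$, let $G(\alpha,\beta)$ be the undirected graph on $V\cup W$ with the following edges:
\begin{itemize}
\item the edges $\alpha(u)u$ for all $u\in W$,
\item the edges $u\beta(u)$ for all $u\in W$ with $\beta(u)\notin Z$, and
\item the edges of a fixed path $z_1,\ldots,z_{n/K}$ through the roots.
\end{itemize}
The cycles that meet $Z$ are thus cut into paths starting in the roots. So $G(\alpha,\beta)$ is a tree if $\rooted_n$ accepts. Otherwise, every rootless cycle gives a connected component of $G(\alpha,\beta)$ that is a cycle, except that a loop gives a single edge held by both players.

\subsection{Arbitrary Partitions}

Theorem~\ref{thm:mw} requires a lower bound for all balanced partitions. Hajnal, Maass and Tur\'an~\cite{HMT} deal with arbitrary partitions by means of the regularity lemma. We use two other facts instead. By a theorem of Mader, every graph of average degree at least $4k$ has a $k$-connected subgraph, see~\cite[Section~1.4]{Diestel}. By a theorem of Thomas and Wollan~\cite{TW}, every $10k$-connected graph is \emph{$k$-linked}: for any $2k$ distinct vertices $s_1,t_1,\ldots,s_k,t_k$, there are vertex-disjoint paths joining $s_i$ to $t_i$ for all $i\in[k]$.

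\begin{theorem}\label{thm:communication}
Let $f$ be one of $\conn_N$, $\forest_N$ and $\tree_N$. For every balanced partition $\Pi$ of its variables, both $\ccd(f,\Pi)$ and $\rcc(f,\Pi)$ are $\Theta(N\log N)$.
\end{theorem}
\begin{proof}
The upper bounds are in Example~\ref{ex:upper}. For the lower bounds, let $N$ be large and choose the largest even $D$ with $n=D^{640}\le N/600$. Then $n=\Omega(N)$. By Corollary~\ref{cor:rooted}, it suffices to reduce $\rooted_n$ to $f$ without communication.

Put every vertex of $[N]$ into one of two sets $S_A$ and $S_B$ independently and uniformly at random. The number of Alice's edges inside $S_A$ has mean at least $N(N-1)/24$ and variance $O(N^3)$, and so has the number of Bob's edges inside $S_B$. By Chebyshev's inequality, we can fix a choice for which both numbers are at least $N^2/30$. The two graphs then have average degree at least $N/15\ge40n$. So there are vertex-disjoint, connected and $n$-linked graphs $H_A$ and $H_B$ that consist of edges of Alice and Bob, respectively. For every $x\in V\cup W$, choose distinct \emph{terminals} $x^A$ in $H_A$ and $x^B$ in $H_B$.

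Given $(\alpha,\beta)$, the players select edges as follows.
\begin{itemize}
\item Alice chooses disjoint paths in $H_A$ from $\alpha(u)^A$ to $u^A$ for all $u\in W$. She extends them to a spanning forest of $H_A$ in which every tree contains exactly one of the paths.
\item Bob does the same in $H_B$ for the pairs $u^B,\beta(u)^B$. For every $u$ with $\beta(u)\in Z$, he then removes one edge from the path of $u$.
\item The following edges are always selected by whoever owns them: the edges $x^Ax^B$ for all $x\in V\cup W$, the edges $z_i^Az_{i+1}^B$ for $1\le i<n/K$, and an edge to $z_1^A$ from every vertex outside $H_A$ and $H_B$. None of these lies inside $H_A$ or $H_B$.
\end{itemize}
All other variables are set to $0$. The selected graph has exactly $N-1$ edges. Every vertex is connected to a terminal, and two terminals are connected if and only if the corresponding vertices of $G(\alpha,\beta)$ are. So the selected graph is connected if and only if $\rooted_n$ accepts. Because of the number of edges, the same is true for being a forest or a tree.
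\end{proof}

\subsection{Back to Encodings}

We can now determine the optimal width of encodings.

\begin{theorem}\label{thm:width}
Let $f$ be one of $\conn_N$, $\forest_N$ and $\tree_N$. Every clausal encoding of $f$ has primal treewidth, incidence treewidth, dual treewidth and signed incidence cliquewidth $\Omega(N\log N)$. Conversely, $f$ has an encoding of polynomial size with dependent auxiliary variables and primal treewidth $O(N\log N)$.
\end{theorem}
\begin{proof}
The lower bound follows from Theorems~\ref{thm:mw} and~\ref{thm:communication}.

For the upper bound, we process the edge variables in a fixed order. We maintain for every vertex the smallest vertex of its current component, and one bit that records whether a cycle has been closed. These are $O(N\log N)$ bits. Updating them for one edge variable, and reading off the value of $f$ at the end, can each be done by a circuit of size $O(N\log N)$ and fan-in $2$. We introduce one auxiliary variable for every gate, add the clauses that define it, and require the output to be $1$. Taking one bag for each circuit, containing its gates and its inputs, gives a path decomposition of width $O(N\log N)$.
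\end{proof}

By~\cite[Section~5]{MW}, optimal encodings for the four measures in Theorem~\ref{thm:width} have the same width up to constant factors. So the lower bound is tight for all of them. Moreover, taking $N=k+1$ shows that there are graphs of treewidth $k$ on which connectivity of the selected edges has no encoding of primal treewidth $o(k\log k)$.

\section{Applications}\label{sec:applications}

\subsection{Hamiltonian Cycles from Two Matchings}

In the problem of Raz and Spieker~\cite{RS}, each player holds a perfect matching between two fixed sets of size $N$, and they have to decide whether the union is a Hamiltonian cycle. Since its matrix has rank $2^{O(N)}$, the rank bound is only linear here, even for deterministic protocols.

\begin{corollary}
The deterministic, non-deterministic and randomized communication complexities of this problem are $\Theta(N\log N)$.
\end{corollary}
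\begin{proof}
For the upper bound, Alice sends her matching. For the lower bounds, we reduce from $\rooted_n$ by walking around the tree $G(\alpha,\beta)$. Add a copy $\bar x$ of every $x\in V\cup W$. The two sides are $V\cup\bar W$ and $W\cup\bar V$.

Alice takes the edges $\alpha(u)u$ and their copies. Bob takes the edges $u\beta(u)$ and their copies for $\beta(u)\notin Z$, the edges $u\bar u$ for $\beta(u)\in Z$, and the edges $\bar z_iz_{i+1}$, with indices modulo $n/K$. Both edge sets are perfect matchings between the two sides.

Starting in $z_i$, their union follows the path of $z_i$ to its end, returns along the copy of this path to $\bar z_i$, and continues with $z_{i+1}$. This cycle visits all vertices if and only if there is no rootless cycle. This gives the bounds for $N=2n$. Other values of $N$ are obtained by replacing one edge $\bar z_iz_{i+1}$ by a fixed alternating path.
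\end{proof}

\subsection{Bipartiteness}

For bipartiteness, both answers have certificates of length $O(N)$. We can still get a tight randomized bound by a randomized reduction.

\begin{corollary}
If each player holds a set of edges on $[N]$, then deciding whether their union is bipartite has randomized communication complexity $\Theta(N\log N)$.
\end{corollary}
\begin{proof}
For the upper bound, Alice rejects if her graph is not bipartite and otherwise sends a spanning forest of it.

For the lower bound, consider $G(\alpha,\beta)$, where Alice holds the edges $\alpha(u)u$ and Bob holds all others. Alice subdivides each of her edges independently with probability $1/2$, using $n$ additional vertices. If $\rooted_n$ accepts, the result is a forest and thus bipartite. Otherwise, any fixed rootless cycle becomes an odd cycle with probability $1/2$. So a constant number of runs of a protocol for bipartiteness decides $\rooted_n$ with bounded error.
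\end{proof}

\subsection{Cut Queries and Streaming}

A \emph{cut query} to an unknown graph on $[N]$ specifies a set of vertices and returns the number of edges leaving it. Apers et al.~\cite{Apers} showed that a randomized algorithm can decide connectivity with $O(N)$ such queries.

\begin{corollary}
Every bounded-error randomized algorithm for connectivity makes $\Omega(N)$ cut queries in the worst case. Every bounded-error randomized streaming algorithm for connectivity that makes $p$ passes over the edges uses $\Omega(N\log N/p)$ bits of memory.
\end{corollary}
\begin{proof}
Fix a balanced partition of the edges. The players can answer a cut query by exchanging their two contributions, which takes $O(\log N)$ bits. They can simulate a pass by exchanging the memory contents twice. Both statements thus follow from Theorem~\ref{thm:communication}.
\end{proof}

\section{Conclusion}

We have shown that neither non-determinism nor randomness saves more than a constant factor in the communication needed for connectivity. As a consequence, the straightforward encodings of connectivity, acyclicity and spanning trees have asymptotically optimal treewidth.

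For the design of solvers, this marks a limit of working through encodings. On graphs of treewidth $k$, dedicated algorithms handle connectivity with a factor of $2^{O(k)}$. A solver that is exponential in the width of its input formula needs $2^{\Omega(k\log k)}$ in the worst case, whatever encoding of the constraint it is given. We stress that this statement is asymptotic, and that the constants in our proof are far too small to say anything about instances of practical size.

We end with some open questions. First, our reductions do not cover the problem of deciding whether two given vertices are connected. Its deterministic complexity is $\Theta(N\log N)$~\cite{HMT}, and it would be interesting to know whether the same holds for randomized protocols. Second, the decomposition of Lemma~\ref{lem:decompose} relies on protocols partitioning the inputs into rectangles, so it says nothing about quantum protocols. Finally, we do not know the right constant in Corollary~\ref{cor:rooted}. Improving it substantially would require controlling cycles that are much longer than those we count here.

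\end{document}
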